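\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\wcc}{wCC}
\DeclareMathOperator{\cc}{CC}
\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\title{Two short proofs on the weak Chang's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We simplify the proofs of Eskew's two theorems on the weak Chang's Conjecture at $\omega_2$: it implies weak square if the continuum is at most $\omega_2$, and it is consistent relative to GCH with a $(+2)$-subcompact cardinal. The first proof counts subsequences of injections. The second forces with plain chains of sets, and it yields the full Chang's Conjecture $(\omega_3,\omega_2)\chang(\omega_2,\omega_1)$ from the same hypothesis.
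\end{abstract}

\maketitle

\section{Introduction}

What does it take to obtain a form of Chang's Conjecture at $\omega_2$, and what does such a principle say about $\omega_2$-trees? Eskew \cite{eskew} addressed both questions for the weak Chang's Conjecture $\wcc(\omega_2,\cof(\omega_1))$. He proved that, together with $2^\omega\leq\omega_2$, it produces a special $\omega_2$-Aronszajn tree. This is the combinatorial obstruction behind his counterexample to a claim in \cite{neeman} about iterated side conditions. He also proved the principle consistent relative to GCH with a $(+2)$-subcompact cardinal. We give short, self-contained proofs of both theorems. The other results of \cite{eskew}, including those on ambitious cardinals, are not treated here.

The first theorem, stated in its general form as Theorem \ref{square}, extends a result of Cox and Eskew \cite{coxeskew} on weakly presaturated ideals. The proofs in \cite{coxeskew} and \cite{eskew} code surjections by prewellorderings, pass to a second elementary submodel, and show that a certain family of images is independent of the code. They then define clubs and verify coherence in three cases, according to cofinalities in auxiliary models. We keep two of their ideas: models with the same intersection with $\omega_2$ contain the same countable sequences from $\omega_2$, and any two filtrations of an ordinal agree on a club. The simplification is to read a cofinal subset of $\alpha$ directly from an injection $\alpha\to\omega_1$, by taking the places where its value is smaller than all later values. This one definition covers all cofinalities, and neither the coding nor the second submodel is needed.

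Eskew's proof of the second theorem starts from the model of $(\omega_4,\omega_3)\chang(\omega_2,\omega_1)$ built by Eskew and Hayut \cite{eh}. It obtains countably closed witnesses from a result of Adolf \cite{adolf}, and then applies a decorated version of Neeman's forcing with models of two types. We work directly from the subcompact cardinal, using the product of a L\'evy collapse with a version of Todor\v{c}evi\'c's collapse by $\in$-chains (see \cite{todo} for the method). Our poset is small enough that an entire Chang structure has a master condition, so Theorem \ref{forcing} gives $(\omega_3,\omega_2)\chang(\omega_2,\omega_1)$ at no extra cost. Kunen's method \cite{kunen} obtains that principle from a huge cardinal, and, as reported in \cite[\S6]{eskew}, the improvement in \cite{eh} does not get down to almost-hugeness. We know of no earlier derivation from subcompactness.

In \S\ref{sec:square} we derive weak square, and in \S\ref{sec:forcing} we carry out the forcing construction. The two sections are independent. Only textbook facts about elementary submodels and forcing are used in the proofs.

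We write $\ot(x)$ for the order-type of a set of ordinals $x$, and $H_\theta$ for the collection of sets of hereditary size less than $\theta$. For an infinite regular $\mu$, the principle $\wcc(\mu^+,\cof(\mu))$ asserts the following. For every $F:(\mu^{++})^{<\omega}\to\mu^{++}$, there is $\delta<\mu^+$ of cofinality $\mu$ such that, for each $\alpha<\mu^+$, some $z\subseteq\mu^{++}$ closed under $F$ has $z\cap\mu^+=\delta$ and $\ot(z)>\alpha$. Chang's Conjecture $(\mu^{++},\mu^+)\chang(\mu^+,\mu)$, abbreviated $\cc(\mu^+)$, asserts that for every such $F$, some $z\subseteq\mu^{++}$ closed under $F$ has $|z|=\mu^+$ and $|z\cap\mu^+|=\mu$.

\section{Weak square and traces of injections}
\label{sec:square}

We begin with the relevant definitions. A \emph{$\square^*_\mu$-sequence} assigns to each limit ordinal $\beta<\mu^+$ a nonempty family $\calC_\beta$ of at most $\mu$ clubs in $\beta$, all of order-type at most $\mu$, so that $C\cap\gamma\in\calC_\gamma$ whenever $C\in\calC_\beta$ and $\gamma<\beta$ is a limit point of $C$. By Jensen \cite{jensen}, such a sequence exists exactly when there is a special $\mu^+$-Aronszajn tree.

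Let $e$ be an injective sequence of ordinals. The \emph{trace} $\tr_z(e)$ of $e$ on a set $z$ is the sequence that remains after deleting the terms not in $z$. Formally, $\tr_z(e)=e\circ\pi$, where $\pi$ is the increasing enumeration of $e^{-1}[z]$. Note that $\tr_z(e)=\tr_z(\tr_y(e))$ when $z\subseteq y$. As in the familiar proof that every real sequence has a monotone subsequence, we consider the set of \emph{low points} of $e$:
\[
L(e)=\{\xi\in\dom(e): e(\xi)<e(\eta)\text{ for all }\eta\in\dom(e)\text{ above }\xi\}.
\]
If we delete from $e$ all terms greater than or equal to an ordinal $i$, then a surviving term is at a low point afterwards if and only if it was before, because every deleted term is larger than it.

\begin{theorem}[Eskew]
\label{square}
If $\mu$ is regular and $2^{<\mu}\leq\mu^+$, then $\wcc(\mu^+,\cof(\mu))$ implies $\square^*_\mu$.
\end{theorem}

\begin{proof}
Any choice of cofinal $\omega$-sequences witnesses $\square^*_\omega$, so let $\mu>\omega$. Put $\kappa=\mu^+$.

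\begin{claim}
\label{traces}
There are injections $e_\alpha:\alpha\to\mu$, for $\alpha<\kappa$, such that for each $i<\mu$, the set $\{\tr_i(e_\alpha):\alpha<\kappa\}$ has size at most $\mu$.
\end{claim}

\begin{proof}[Proof of claim]
Since $\mu$ is regular, $\kappa^{<\mu}=\kappa\cdot2^{<\mu}=\kappa$. Let $\vec s=\la s_\zeta:\zeta<\kappa\ra$ list ${}^{<\mu}\kappa$, and let $\vec\sigma$ be a sequence of surjections $\sigma_\xi:\mu\to\xi$, for $0<\xi<\kappa$. Apply $\wcc(\kappa,\cof(\mu))$ to a function coding the Skolem functions of $\mathfrak A=\la H_{\kappa^+},\in,\vec s,\vec\sigma\ra$, restricted to ordinals. We obtain $\delta<\kappa$ of cofinality $\mu$ and models $M_\alpha\prec\mathfrak A$, for $\alpha<\kappa$, with $M_\alpha\cap\kappa=\delta$ and $\ot(M_\alpha\cap\kappa^+)>\alpha$.

Take the ordinal $\gamma_\alpha\in M_\alpha$ with $\ot(M_\alpha\cap\gamma_\alpha)=\alpha$, and an injection $g_\alpha:\gamma_\alpha\to\kappa$ in $M_\alpha$. Composing $g_\alpha$ with the increasing enumeration of $M_\alpha\cap\gamma_\alpha$ gives an injection $f_\alpha:\alpha\to\delta$.

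Fix $z\subseteq\delta$ of size less than $\mu$. As $\cf(\delta)=\mu$, there are $\xi<\delta$ and $i<\mu$ such that $y=\sigma_\xi[i]$ includes $z$. This $y$ belongs to every $M_\alpha$. Hence $g_\alpha^{-1}[y]$ is an element of $M_\alpha$ of size less than $\mu$, and therefore a subset of $M_\alpha$. It follows that
\[
\tr_y(f_\alpha)=\tr_y(g_\alpha)\in M_\alpha\cap{}^{<\mu}\kappa=\{s_\zeta:\zeta<\delta\}.
\]
So $\tr_z(f_\alpha)=\tr_z(\tr_y(f_\alpha))$ takes at most $\mu$ values as $\alpha$ varies. Now fix a bijection $h:\delta\to\mu$ and set $e_\alpha=h\circ f_\alpha$. This works because $\tr_i(e_\alpha)=h\circ\tr_{h^{-1}[i]}(f_\alpha)$.
\end{proof}

Let $X_\alpha=L(e_\alpha)$. For $\beta<\alpha$, the point of $[\beta,\alpha)$ at which $e_\alpha$ is least belongs to $X_\alpha$, so $X_\alpha$ is cofinal in $\alpha$. Also, $e_\alpha$ maps $X_\alpha\cap\beta$ into the ordinal $e_\alpha(\beta)$, so $|X_\alpha\cap\beta|<\mu$.

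\begin{claim}
\label{thin}
For each $\beta<\kappa$, the set $\{X_\alpha\cap\beta:\beta\leq\alpha<\kappa\}$ has size at most $\mu$.
\end{claim}

\begin{proof}[Proof of claim]
Write $b_i=e_\beta^{-1}[i]$ for $i<\mu$, and let $\alpha>\beta$. Since $\mu$ is regular and uncountable, there is $i<\mu$ above $e_\alpha(\beta)$ that is closed under the partial function $e_\alpha\circ e_\beta^{-1}$ and its inverse. Then $b_i=\beta\cap e_\alpha^{-1}[i]$. Thus $b_i$ is an initial segment of $e_\alpha^{-1}[i]$, and it includes $X_\alpha\cap\beta$ because $i>e_\alpha(\beta)$. For $\xi\in b_i$, the term $e_\alpha(\xi)$ occupies position $\ot(b_i\cap\xi)$ in $\tr_i(e_\alpha)$. By the observation preceding the theorem,
\[
X_\alpha\cap\beta=\{\xi\in b_i:\ot(b_i\cap\xi)\in L(\tr_i(e_\alpha))\}.
\]
With $\beta$ fixed, the right side depends only on the pair $\la i,\tr_i(e_\alpha)\ra$. By Claim \ref{traces}, there are at most $\mu$ such pairs.
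\end{proof}

It remains to take closures in the usual way. For a limit $\beta<\kappa$, let $\calC_\beta$ consist of the closures in $\beta$ of those sets $X_\alpha\cap\beta$, with $\beta\leq\alpha<\kappa$, that are cofinal in $\beta$. The case $\alpha=\beta$ shows that $\calC_\beta\neq\emptyset$, and Claim \ref{thin} gives $|\calC_\beta|\leq\mu$. Suppose $C\in\calC_\beta$ comes from $X_\alpha$, and $\gamma<\beta$. Then $C\cap\gamma$ is the closure of $X_\alpha\cap\gamma$ in $\gamma$, so it has size less than $\mu$. Hence $\ot(C)\leq\mu$. Finally, if $\gamma$ is a limit point of $C$, then $X_\alpha\cap\gamma$ is cofinal in $\gamma$, and so $C\cap\gamma\in\calC_\gamma$.
\end{proof}

\section{$\cc(\omega_2)$ from a $(+2)$-subcompact cardinal}
\label{sec:forcing}

Recall from \cite[\S3]{eh} that $\kappa$ is \emph{$(+2)$-subcompact} if for every $A\subseteq H_{\kappa^{++}}$, there are a cardinal $\rho$ with $\rho^{++}<\kappa$, a set $B\subseteq H_{\rho^{++}}$, and an elementary embedding
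\[
j:\la H_{\rho^{++}},\in,B\ra\to\la H_{\kappa^{++}},\in,A\ra
\]
with critical point $\rho$ and $j(\rho)=\kappa$. Throughout this section, we assume GCH, we fix a $(+2)$-subcompact $\kappa$ and an infinite regular $\mu<\kappa$, and we write $\lambda=\kappa^{++}$ and $H=H_{\kappa^+}$, both computed in the ground model.

We first enlarge the range of such an embedding. Adding small objects to a Chang structure is a known technique. For related results on finding Chang structures with prescribed cofinalities or closure, see \cite{adolf} and \cite[Lemma 4.20]{limits}, the latter due to Eskew.

\begin{lemma}
\label{model}
For every $A\subseteq H_\lambda$, there are a cardinal $\nu$ with $\mu<\nu<\kappa$ and a model $M\prec\la H_\lambda,\in,A\ra$ such that:
\begin{enumerate}
\item $\nu+1\subseteq M$, and $M$ is closed under sequences of length less than $\mu$;
\item $|M\cap H|=\nu$ and $|M\cap\lambda|=\nu^+$.
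\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak A=\la H_\lambda,\in,A\ra$. Take $j$ and $\rho$ as above for a predicate coding both $A$ and $\mu$, and let $X\prec\mathfrak A$ be the range of $j$. Then $\mu\in X\cap\kappa=\rho$. Since $j(s)=j\circ s$ for every sequence $s$ from $H_{\rho^{++}}$ of length less than $\mu$, the model $X$ is closed under such sequences. Put $\nu=\rho^+$. By GCH, $|X|=|X\cap\lambda|=\nu^+$, while $X\cap H=j[H_\nu]$ has size $\nu$. Define
\[
M=\{f(x):f\in X\text{ is a function with domain }H_\kappa\text{, and }x\in H_\nu\}.
\]
The constant functions and the identity show that $X\cup H_\nu\subseteq M$. Thus $|M|=|M\cap\lambda|=\nu^+$.

Suppose $\eta<\mu$, and $f_i(x_i)$, for $i<\eta$, are members of $M$ presented in this way. Then $\la f_i:i<\eta\ra\in X$ and $x=\la x_i:i<\eta\ra\in H_\nu$. So $X$ contains a function $g$ on $H_\kappa$ that sends each $\eta$-sequence $y$ to $\la f_i(y(i)):i<\eta\ra$. Hence $\la f_i(x_i):i<\eta\ra=g(x)\in M$.

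In particular, $M$ is closed under finite tuples, so it suffices to check the Tarski--Vaught criterion for a formula $\varphi$ with a single parameter $f(x)$. Since $X\prec\mathfrak A$, there is a function $g\in X$ on $H_\kappa$ such that $g(y)$ witnesses $\mathfrak A\models\exists v\,\varphi(v,f(y))$ whenever a witness exists. Then $g(x)\in M$ is as required. So $M\prec\mathfrak A$, and $\nu\in M$ because $\rho\in H_\nu\subseteq M$.

Finally, suppose $f(x)\in M\cap H$. Replacing the values of $f$ outside $H$ by $\emptyset$ gives a function in $X$ with the same value at $x$. As $|H_\kappa|=\kappa$, this function lies in $X\cap H$. Therefore $|M\cap H|\leq|X\cap H|\cdot|H_\nu|=\nu$.
\end{proof}

Write $a\sqsubset b$ when $a\in b$ and $a\subseteq b$. This relation is transitive and well-founded. For a cardinal $\nu$ with $\mu<\nu<\kappa$, let $\mathbb Q_\nu$ be the collection of sets $q\subseteq[H]^{\leq\nu}$ of size less than $\mu$ that are linearly ordered by $\sqsubset$. Order $\mathbb Q_\nu$ by reverse inclusion, and put
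\[
\mathbb P_\nu=\col(\mu,\nu)\times\mathbb Q_\nu.
\]
Coordinatewise unions give lower bounds for descending sequences of length less than $\mu$, so $\mathbb P_\nu$ adds no sequences of ordinals of such lengths. Also $\mathbb P_\nu\subseteq H$, so $|\mathbb P_\nu|\leq\kappa^+$ and $\lambda$ is preserved.

To find a suitable $\nu$, we reflect counterexamples for all $\nu$ simultaneously. This device is taken from Hayut \cite{hayut} and Eskew--Hayut \cite[\S3]{eh}. The amalgamation below is the standard one for $\in$-chains.

\begin{theorem}
\label{forcing}
Assume GCH, let $\kappa$ be $(+2)$-subcompact, and let $\mu<\kappa$ be regular. Then for some $\nu$, the poset $\mathbb P_\nu$ forces both $\cc(\mu^+)$ and $\wcc(\mu^+,\cof(\mu))$.
\end{theorem}

\begin{proof}
In $V$, let $\calS_\nu$ be the set of all $z\subseteq\lambda$ of size $\nu^+$ such that $z\cap\nu^+$ is an ordinal strictly between $\nu$ and $\nu^+$, of cofinality at least $\mu$.

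\begin{claim}
\label{stationary}
For some $\nu$, the poset $\mathbb P_\nu$ forces that for every $F:\lambda^{<\omega}\to\lambda$, some member of $\check\calS_\nu$ is closed under $F$.
\end{claim}

\begin{proof}[Proof of claim]
Otherwise, choose for each $\nu$ a condition $p_\nu\in\mathbb P_\nu$ and a name $\dot F_\nu$ that $p_\nu$ forces to be a counterexample. Let $A\subseteq H_\lambda$ code the map $\nu\mapsto p_\nu$ and the relation
\[
\{\la\nu,p,s,\gamma\ra: p\in\mathbb P_\nu,\ s\in\lambda^{<\omega},\ \gamma<\lambda,\ p\Vdash\dot F_\nu(\check s)=\check\gamma\}.
\]
Take $\nu$ and $M$ from Lemma \ref{model}, and put $z=M\cap\lambda$ and $N=M\cap H$. Every element of $M$ of size at most $\nu$ is a subset of $M$. So $M\cap\nu^+$ is an ordinal above $\nu$. It is below $\nu^+$ because $|N|=\nu$, and its cofinality is at least $\mu$ by the closure of $M$. Thus $z\in\calS_\nu$. The same fact about small elements of $M$ gives
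\begin{equation}
\tag{$*$}
a\sqsubset N\quad\text{whenever }a\in q\in\mathbb Q_\nu\cap M.
\end{equation}

Write $p_\nu=\la c_0,q_0\ra$. Since $p_\nu\in M$ and $N\in[H]^{\leq\nu}$, it follows from $(*)$ that $p^*=\la c_0,q_0\cup\{N\}\ra$ is a condition below $p_\nu$. We reach a contradiction by showing that $p^*$ forces $z$ to be closed under $\dot F_\nu$.

Let $s\in z^{<\omega}$ and $\la c,q\ra\leq p^*$. The condition $\la c,q\cap N\ra$ extends $p_\nu$. It belongs to $M$, since both of its coordinates are subsets of $M$ of size less than $\mu$. By elementarity, it has an extension $\la c',q'\ra\in M$ forcing $\dot F_\nu(\check s)=\check\gamma$ for some $\gamma\in z$. Each $a\in q'$ satisfies $a\sqsubset N$ by $(*)$. Each $b\in q\setminus N$ satisfies $b=N$ or $N\sqsubset b$, since $q$ is a chain containing $N$. Therefore $q'\cup q=q'\cup(q\setminus N)$ is a chain. So $\la c',q'\cup q\ra$ is an extension of $\la c,q\ra$ forcing $\dot F_\nu(\check s)\in\check z$, as desired.
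\end{proof}

Fix $\nu$ as in the claim, let $\theta=(\nu^+)^V$, and let $G\subseteq\mathbb P_\nu$ be generic. In $V[G]$, the cardinal $\mu$ is regular and $|\nu|=\mu$. There is no surjection from $\nu$ onto $\theta$, since no member of $\calS_\nu$ could be closed under it. Hence $\theta=\mu^+$.

The second coordinates of the conditions in $G$ combine into a single $\sqsubset$-chain. Its union is $H$ by density: given $q\in\mathbb Q_\nu$ and $x\in H$, we can put $\{x\}\cup q\cup\bigcup q$ on top of $q$. The chain is well-ordered, and each of its members has size at most $\mu$ in $V[G]$ and contains all its predecessors as elements. So the chain has length at most $\theta$, and $|H|\leq\theta$. Since $(\kappa^+)^V\subseteq H$ and $\lambda$ is preserved, $\lambda=\mu^{++}$.

In $V[G]$, each $z\in\calS_\nu$ has size $\mu^+$, and hence order-type at least $\mu^+$. Moreover, $z\cap\mu^+$ is an ordinal below $\mu^+$. Its cofinality is exactly $\mu$, since no shorter sequences were added. Claim \ref{stationary} now gives both $\cc(\mu^+)$ and $\wcc(\mu^+,\cof(\mu))$.
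\end{proof}

Taking $\mu=\omega_1$, we recover the consistency theorem of \cite[\S6]{eskew} with a stronger conclusion.

\begin{corollary}
Relative to ZFC $+$ GCH $+$ ``there is a $(+2)$-subcompact cardinal,'' it is consistent that $\wcc(\omega_2,\cof(\omega_1))$ and $(\omega_3,\omega_2)\chang(\omega_2,\omega_1)$ both hold.
\end{corollary}

\end{document}
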